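\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\K}{\mathcal K}
\newcommand{\C}{\mathfrak C}
\newcommand{\B}{\mathfrak B}
\newcommand{\Pw}{\mathcal P}
\newcommand{\LS}{\operatorname{LS}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\gl}{\operatorname{gl}}
\newcommand{\Ord}{\mathrm{Ord}}
\newcommand{\lk}{\preceq_{\K}}
\newcommand{\rest}{{\restriction}}
\renewcommand{\phi}{\varphi}

\begin{document}

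\title[Categoricity in Metric AECs]{Eventual categoricity in\\ Metric Abstract Elementary Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove in ZFC that a metric abstract elementary class which is categorical in one sufficiently large density character is categorical in all sufficiently large density characters. The threshold depends only on the L\"owenheim--Skolem number.

We do not assume amalgamation, tameness, homogeneity or continuity of types, and the categoricity cardinal need not be a successor.
\end{abstract}

\maketitle

\section{Introduction}

The main test question for abstract elementary classes (AECs) has been Shelah's Eventual Categoricity Conjecture. Classes of complete metric structures are usually not AECs, since the union of a chain has to be completed. For them the size $\|M\|$ of a model is its density character, and the question takes the following form.

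\begin{conjecture}\label{conj}
For every cardinal $\theta$ there is a cardinal $H(\theta)$ such that every metric abstract elementary class $\K$ with $\LS(\K)\leq\theta$ which is categorical in some $\lambda\geq H(\theta)$ is categorical in every $\mu\geq H(\theta)$.
\end{conjecture}

The framework is due to Hirvonen and Hyttinen \cite{HiHy}. Consider structures in a fixed vocabulary whose universes are complete metric spaces, and whose functions and real-valued predicates are continuous. A \emph{metric AEC} is a class $\K$ of such structures with a partial order $\lk$ refining the substructure relation, both invariant under isomorphism, such that:
\begin{enumerate}
\item if $M_0\subseteq M_1$ and $M_0,M_1\lk N$, then $M_0\lk M_1$;
\item the completion of the union of a $\lk$-chain is in $\K$, extends each member of the chain, and is $\lk$ every common extension of them;
\item there is an infinite cardinal $\LS(\K)$, at least the size of the vocabulary, such that each $A\subseteq N\in\K$ lies in some $M\lk N$ with $\|M\|\leq|A|+\LS(\K)$.
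\end{enumerate}
Examples are Hilbert spaces, Banach spaces, and the models of any theory in continuous logic. Every AEC is an example, with the discrete metric.

Ben Yaacov \cite{BY} and Shelah and Usvyatsov \cite{ShUs} proved Morley's theorem for metric classes with compactness. Hirvonen and Hyttinen \cite{HiHy} proved a categoricity transfer for homogeneous metric AECs. Work towards a transfer without homogeneity has produced results on stability \cite{Za}, limit models \cite{ViZa} and tameness \cite{BoZa}. To our knowledge no transfer was available in ZFC even for tame metric AECs with amalgamation. The model for such a transfer is the theorem of Grossberg and VanDieren.

\begin{fact}[\cite{GrVa}]\label{gv}
Let $\K$ be a $\chi$-tame AEC with amalgamation, joint embedding and arbitrarily large models. If $\lambda>\LS(\K)$, $\lambda\geq\chi$ and $\K$ is categorical in $\lambda^+$, then $\K$ is categorical in every $\mu\geq\lambda^+$.
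\end{fact}

Much more is now known in the discrete case. Shelah and Vasey \cite{ShVa} proved eventual categoricity for AECs from a proper class of strongly compact cardinals, and a recent preprint of OpenAI \cite{OA} proves it in ZFC. These theorems do not apply to metric classes. One can pass to an AEC of dense substructures \cite{Bo}, but categoricity is lost on the way. Esp\'indola \cite{Es} has announced results for accessible categories with directed colimits under the Singular Cardinal Hypothesis. We use none of these results, and we claim no priority for the discrete case of any statement below.

\begin{theorem}\label{intro thm}
Conjecture \ref{conj} is a theorem of ZFC.
\end{theorem}

We follow the plan behind Fact \ref{gv}, which descends from \cite{BaLa}. One finds a minimal type with a small root, shows that it has no Vaughtian pairs, and deduces that a large model realizes it often enough to realize every type. Tameness carries information up from the root, and direct limits carry types through limit stages.

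There are three obstacles. First, we have neither amalgamation nor tameness. Sections \ref{s:prelim} and \ref{s:tame} extract substitutes from Ehrenfeucht--Mostowski models. Second, minimal types in the usual sense do not exist even in Hilbert space. In Section \ref{s:min} we ask instead for uniqueness among the types at distance zero from a given one. Third, without amalgamation we cannot appeal to the uniqueness of saturated models. Sections \ref{s:iso} and \ref{s:prime} build prime models over Morley sequences of a minimal type. Section \ref{s:vp} uses them to exclude Vaughtian pairs, and Section \ref{s:main} shows that every large model is one of them.

Several other ideas are borrowed. The use of infinitary elementarity at cardinals of cofinality $\omega$ comes from Chapter IV of \cite{Sh}. Systems of models indexed by finite sets come from Shelah's excellent classes \cite{Sh87}; see also \cite{ShVa}. The use of primes to treat limit cardinals follows \cite{Va}. Our main device is Lemma \ref{sandwich}, which interleaves isolated diagrams with Ehrenfeucht--Mostowski diagrams. It does the work which the weak diamond does in \cite{Sh87,ShVa}.

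\section{Preliminaries}\label{s:prelim}

Until the proof of Theorem \ref{intro thm}, $\K$ is a metric AEC which is categorical in a proper class of cardinals. Submodels and embeddings are always meant in the sense of $\lk$. As usual, axiom (2) gives direct limits of all directed systems. We write $\cl$ for metric closure.

\begin{fact}[\cite{MaPa,LiRo}; see also \cite{Bo}]
If a metric AEC $\K$ has arbitrarily large models, there are a cardinal $\theta_0\geq\LS(\K)$ and a functor $E$ from linear orders to $\K$ which preserves direct limits and satisfies $\|E(I)\|=|I|$ for $|I|\geq\theta_0$.
\end{fact}

We regard $E(S)$ as a submodel of $E(I)$ when $S\subseteq I$, and call $S$ a \emph{support} of any tuple from $E(S)$. Elements with finite support are dense, so every element has a countable support. The letter $\theta$ denotes a cardinal $\geq\theta_0$, and a \emph{$\theta$-tuple} has length $<\theta^+$. Sets are identified with enumerations of them. A \emph{pattern} is the isomorphism type of a pair $(S,a)$ with $a$ a tuple from $E(S)$. There are at most $2^\theta$ patterns of $\theta$-tuples with $|S|\leq\theta$.

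The next proposition is a form of a claim in \cite[Chapter IV]{Sh}. Boney and Vasey \cite{BoVa} found a gap in the original argument, so we give a full proof.

\begin{proposition}[Types]\label{types}
There is an increasing cardinal function $g$, and an assignment of a \emph{type} to each $\theta$-tuple in each model of density $\geq g(\theta)$, with the following properties. We write $\equiv$ for equality of types.
\begin{enumerate}
\item Embeddings between such models preserve types. The type of a tuple determines those of its subtuples, and the empty tuple has only one type.
\item If $a\in M$, $a'\in M'$ and $b\in M$ are $\theta$-tuples in such models and $a\equiv a'$, then $ab\equiv a'b'$ for some $b'\in M'$.
\item A type-preserving map is isometric, and it is an embedding if its domain is a submodel.
\item In the models $E(I)$, the type of a tuple depends only on its pattern.
\end{enumerate}
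\end{proposition}

\begin{proof}
Start with the formulas $d(x,y)\leq r$ and, for each $A\in\K$, a formula saying that $x$ enumerates an embedding of $A$. Close under negation, conjunction of any set of formulas, and quantification over any set of variables. We show by induction that each formula is preserved in both directions by all embeddings between sufficiently dense models. Only the quantifier step needs proof.

Suppose that $x,y$ are $\theta$-tuples and that $\phi(x,y)$ is preserved between models of density $\geq\nu_0$. Linear orders amalgamate, so the truth of $\phi$ in such an $E(I)$ depends only on the pattern. Call $b$ a \emph{witness} for $a$ if $\phi(a,b)$ holds. Say that $a$ is \emph{forbidden} in $M$ if it has no witness in any extension of $M$ of density $\geq\nu_0$. There is only a set of patterns. So there is $\nu\geq\nu_0+\theta$ such that, whenever $|S|\leq\theta$ and $a\in E(S)$ is forbidden in some $E(I)$ with $I\supseteq S$, this happens for some $I$ of size $\leq\nu$.

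Let $D$ be a $\nu^+$-saturated dense order without endpoints, of size $2^\nu$. If $X$ is a well-order with a last element, the lexicographic order $X\times D$ is again $\nu^+$-saturated. Fix categoricity cardinals $\lambda\geq2^\nu$ and $\lambda'\geq\lambda^\theta$.

Let $\|M\|=\lambda$. Since $M\cong E(\lambda)$, it has an extension of density $\lambda'$. Going through the $\theta$-tuples of $M$ and adding a witness whenever possible, we reach an extension $M^*$ of density $\lambda'$ in which each of them has a witness or is forbidden. Write $M^*=E((\lambda'+1)\times D)$. Choose $X\subseteq\lambda'+1$ of size $\lambda$, with a last element, such that $M\lk M':=E(X\times D)$. By saturation of $X\times D$ and the choice of $\nu$, each $\theta$-tuple of $M$ has a witness in $M'$ or is forbidden in $M'$.

Iterating $\theta^+$ times gives a model of density $\lambda$ in which every $\theta$-tuple has a witness or is forbidden. By categoricity, all models of density $\lambda$ have this property. Hence $\exists y\,\phi$ is preserved between models of density $\geq\lambda$. This completes the induction.

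Every formula now has an eventual truth value on each pattern. Define a type to be a class of patterns on which all these values agree. For each type $p$ choose a formula $\phi_p$ which is eventually true of exactly the patterns in $p$. Let $g(\theta)$ be a categoricity cardinal above which all $\phi_p$ and $\exists y\,\phi_p$, for $p$ a type of $\theta$-tuples, are preserved. A $\theta$-tuple in a model of density $\geq g(\theta)$ lies in a copy of $E(g(\theta))$, so it satisfies exactly one $\phi_p$. Properties (1)--(4) follow.
\end{proof}

Models of density $\geq g(\theta)$ will be called \emph{$\theta$-saturated}, and type-preserving maps \emph{elementary}. We work mostly in the class model $\C=E(\Ord)$, where every set has a type. An elementary map between subsets of $\C$ extends to any larger set. To \emph{move} a set over $A$ is to replace it by its image under an elementary map fixing $A$. We do not assume that an isomorphism between submodels of $\C$ is elementary.

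Both $\K$ and $E$ are definable from a set parameter, namely their restrictions to models of density $\leq\LS(\K)$ and to finite orders.

\begin{definition}
A cardinal $\kappa$ is \emph{good} if it has cofinality $\omega$, the set $V_\kappa$ contains this parameter, and $V_\kappa$ is a $\Sigma_k$-elementary substructure of the universe. Here $k$ is a fixed integer, large enough for the finitely many formulas that we reflect below. None of these mentions goodness.
\end{definition}

By the reflection theorem there is a proper class of good cardinals, and $\kappa$ always denotes one. A set is \emph{small} if its size is $<\kappa$, and a model is \emph{large} if its density is $\geq\kapp a$. Note that $\kappa=\beth_\kappa$ and that $\kappa$ is closed under $g$. Any small configuration can be moved into $V_\kappa$ by collapsing its support. So if it has an extension with one of the type-invariant properties considered below, it has a small one. We refer to this as \emph{goodness}.

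A map is \emph{locally elementary} if it is elementary on small sets. Every embedding between large models is locally elementary.

\begin{lemma}\label{kappa cat}
An elementary map between small subsets of two models of density $\kappa$ extends to an isomorphism.
\end{lemma}

\begin{proof}
Go back and forth in $\omega$ steps through small submodels with dense unions, and take the completion.
\end{proof}

\begin{notation}
The letter $\B$ denotes an elementary submodel of a sufficiently large $H(\chi)$ which contains the objects under discussion, including the relevant restrictions of $E$ and $\equiv$. It is a \emph{$\kappa$-model} if $|\B|=\kappa$ and $V_\kappa\cup\{\kappa\}\subseteq\B$. We put $X[\B]:=\cl(X\cap\B)$. If $\B$ is a $\kappa$-model and $M\in\B$ is large, then $M[\B]$ is a submodel of $M$ of density $\kappa$: it is the direct limit of the small submodels of $M$ which belong to $\B$.
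\end{notation}

\section{Tameness and direct limits}\label{s:tame}

For an infinite cardinal $\rho$, call a set $I$ of ordinals \emph{$\rho$-spaced} if
\[\rho\subseteq I\subseteq\rho\cup\{\rho\cdot(\alpha+2)\mid\alpha\in\Ord\}.\]
Any subset of $\C$ can be moved so that it has a $\rho$-spaced support.

\begin{lemma}\label{compress}
Suppose that $I\in\B$ is $\rho$-spaced, $\rho+1\subseteq\B$, and $S$ is a set of fewer than $\rho$ ordinals. There is an increasing map $\pi:(I\cap\B)\cup S\to\Ord\cap\B$ which is the identity on $I\cap\B$.
\end{lemma}

\begin{proof}
Group the points of $S\setminus(I\cap\B)$ according to the least $\beta\in I\cap\B$ above them. If $\beta=\rho\cdot(\alpha+2)$, send the group into the interval $(\rho\cdot(\alpha+1),\beta)$. This interval has order type $\rho$, misses $I$, and is contained in $\B$. Points with no such $\beta$ go into $(\sup I,\sup I+\rho)$.
\end{proof}

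\begin{proposition}\label{stable}
\begin{enumerate}
\item There are at most $2^\theta$ types of $\theta$-tuples over a set of size $2^\theta$.
\item Every sequence of $(2^{2^\theta})^+$ many $\theta$-tuples has terms $x_\alpha,x_\beta$ with $\alpha<\beta$ and $x_\alpha x_\beta\equiv x_\beta x_\alpha$.
\item Let $P$ be a set of types of a $\theta$-tuple, each over a subset of $\C$ of size $\leq\theta$. If any $2^\theta$ of them have a common realization, then all of them do.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1) and (3), assume that all the parameters lie in $E(I)$ with $I$ a $\theta^+$-spaced set. Take $\B\supseteq2^\theta+1$ of size $2^\theta$ and closed under $\theta$-sequences. By Lemma \ref{compress}, every type of a $\theta$-tuple over $E(I\cap\B)$ is realized by a member of $\B$. This gives (1). In (3), some member of $\B$ realizes all the types in $P\cap\B$, and by elementarity it realizes $P$.

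Suppose that (2) fails. By the Erd\H os--Rado theorem there is an infinite subsequence $x_n$, with supports $S_n$, such that the isomorphism type of $(S_m\cup S_n,S_m,S_n,x_m,x_n)$ is the same for all $m<n$. For any linear order $L$ we can arrange copies $S_l$, $l\in L$, with this relative position for every increasing pair. The result is a linear order, since each instance of the axioms involves at most three copies. Take $|L|>2^\theta$ with a dense subset $L_0$ of size $\leq2^\theta$. The tuples $x_l$ realize more than $2^\theta$ types over $\{x_l\mid l\in L_0\}$, contradicting (1).
\end{proof}

An \emph{EM-set} is an elementary image of a set $F\cup E(I_1)\cup\dots\cup E(I_n)$, where $F\subseteq\C$ is finite and the $I_j$ are sets of ordinals.

\begin{fact}[Nash-Williams \cite{NW}]\label{nw}
Given transfinite words $w_0,w_1,\dots$ over a finite alphabet, there are $m<n$ such that $w_m$ is a subsequence of $w_n$.
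\end{fact}

\begin{proposition}[Tameness]\label{tame}
For each $\theta$ there is a cardinal $\theta^\dagger\geq\theta$ such that two $\theta$-tuples with different types over an EM-set have different types over a subset of it of size $\leq\theta^\dagger$.
\end{proposition}

\begin{proof}
We may absorb $F$ into the tuples. If there is no bound, choose for $\xi<(2^\theta)^+$ tuples $x_\xi,x'_\xi$ which differ over $W_\xi=\bigcup_jE(I^\xi_j)$, but not over any subset of size $\leq\sup_{\zeta<\xi}|W_\zeta|$. Let $S_\xi$ be a support of $x_\xi x'_\xi$ of size $\leq\theta$, and colour each ordinal $\alpha$ by $\{j\mid\alpha\in I^\xi_j\}$. We may assume that $n$, the pattern of $x_\xi x'_\xi$ on $S_\xi$, and the colouring of $S_\xi$ do not depend on $\xi$.

The set $S_\xi$ has at most $\theta$ gaps, and the points of $\bigcup_jI^\xi_j$ in each gap spell a word of colours. Let $\zeta<\xi$. If in every gap the word of $\zeta$ were a subsequence of the word of $\xi$, an increasing map would send $x_\zeta x'_\zeta$ to $x_\xi x'_\xi$ and $W_\zeta$ into $W_\xi$. This contradicts the choice of $x_\xi,x'_\xi$. So some gap fails. By $(2^\theta)^+\to(\omega)^2_\theta$, the same gap fails for all pairs from an infinite set, contradicting Fact \ref{nw}.
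\end{proof}

Call a set $W$ \emph{tame} if each small subset of $W$ lies in a small EM-set contained in $W$. Large models are tame, by saturation. If $\theta<\kappa$, then $\theta^\dagger<\kappa$ by goodness. So two $\theta$-tuples which agree over all subsets of size $\theta^\dagger$ of a tame set $W$ agree over all its small subsets. We then say that they have the same \emph{local type} over $W$.

\begin{lemma}\label{match}
Let $W\subseteq\C$ be tame, $N$ large, and $h:W\to N$ locally elementary. Suppose that $y\in\C$ and $y'\in N$ are small tuples which \emph{match}, meaning that $yZ\equiv y'h(Z)$ for all small $Z\subseteq W$.
\begin{enumerate}
\item For each small $z'\in N$ there is $z\in\C$ such that $yz$ matches $y'z'$.
\item If $\|N\|=\kappa$, there is an embedding $f:N\to\C$ with $f\circ h=\id_W$ and $f(y')=y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y'z'$ be a $\theta$-tuple, with $\theta<\kappa$. For $\theta^\dagger\leq\nu<\kappa$, Proposition \ref{stable}(3) gives $z_\nu$ with $yz_\nu Z\equiv y'z'h(Z)$ whenever $|Z|\leq\nu$. By tameness all the $yz_\nu$ have the same local type over $W$, so any one of them proves (1).

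For (2), apply (1) along an increasing sequence of small submodels of $N$ which contain $y'$ and have dense union. The resulting embedding satisfies $d(f(c),w)=d(c,h(w))$ for all $c\in N$ and $w\in W$. Hence $f(h(w))=w$.
\end{proof}

We pass through limit stages by direct limits, as in \cite[Section 2]{GrVa}.

\begin{definition}\label{run}
Let $\langle W_\alpha\rangle$ be an increasing chain, of length $<\kappa$, of tame subsets of $\C$ of density $\leq\kappa$. A \emph{run} along it consists of submodels $N_\alpha\supseteq W_\alpha$ of $\C$ of density $\kappa$, and commuting embeddings $f_{\alpha\beta}:N_\alpha\to N_\beta$ fixing $W_\alpha$.

The chain is \emph{smooth} if, at each limit $\delta$, we have $W_\delta=\cl(\bigcup_{\alpha<\delta}W_\alpha)$, and for every run below $\delta$ the induced map from $W_\delta$ into the direct limit is locally elementary.
\end{definition}

\begin{remark}\label{run remark}
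A continuous chain of models of density $\kappa$ is smooth, because the induced map is an embedding. Along a smooth chain, Lemma \ref{match}(2) continues any run at a limit $\delta$, with $N_\delta$ a copy of the direct limit.

We often follow a small tuple $x_\alpha=f_{0\alpha}(x_0)$ along a run. By the same lemma, $x_{\alpha+1}$ can be taken to be any tuple with the same local type as $x_\alpha$ over $W_\alpha$. All later $x_\beta$ then have this local type over $W_\alpha$.
\end{remark}

\section{Rooted minimal types}\label{s:min}

Put $\theta_1:=\theta_0^\dagger$ and $\sigma_0:=(2^{2^{\theta_1}})^+$. Both are small.

\begin{definition}
A \emph{global type} $p$ assigns to each set $A\subseteq\C$ a type $p\rest A$ of one element, compatibly with restriction. We require that it have a \emph{base}: a set $C$ of size $\leq\sigma_0$ such that $f(p\rest A)=p\rest f(A)$ for every elementary map $f$ on a set $A\supseteq C$ which fixes $C$. It is \emph{non-algebraic} if, for some $\varepsilon>0$ and every $A$, the realizations of $p\rest A$ have distance $\geq\varepsilon$ from $A$.

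An element is \emph{$p$-generic} over $W$ if it realizes $p\rest Z$ for each small $Z\subseteq W$. It is \emph{almost $p$-generic} over $W$ if, for each such $Z$, it is a limit of realizations of $p\rest Z$.
\end{definition}

The last two notions make sense in any large model containing a copy of the base. By Proposition \ref{tame}, a global type is determined by its restrictions to sets of size $\leq\theta_1$.

\begin{lemma}\label{global}
\begin{enumerate}
\item Let $M$ be a large submodel of $\C$ and $a\in\C$. There is a unique global type $\gl(a/M)$ with a base in $M$ for which $a$ is generic over $M$. It is non-algebraic if $a\notin M$.
\item Along a continuous chain $\langle M_\alpha\mid\alpha\leq\sigma_0^+\rangle$ of large submodels, $\gl(a/M_\alpha)$ is constant from some $\alpha<\sigma_0^+$ on.
\item Suppose that $A$ contains bases of $p$ and $q$. If $a\models p\rest A$ and $b\models q\rest Aa$, then $a\models p\rest Ab$.
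\end{enumerate}
\end{lemma}

\begin{proof}
(1) There is $C\subseteq M$ of size $\leq\sigma_0$ such that $Z\equiv_CZ'$ implies $aZ\equiv aZ'$ for all $\theta_1$-tuples $Z,Z'$ from $M$. Otherwise choose $Z_\alpha,Z'_\alpha,a_\alpha$ in $M$ for $\alpha<\sigma_0$ as follows. The tuples $Z_\alpha$ and $Z'_\alpha$ have the same type over all earlier choices, $aZ_\alpha\not\equiv aZ'_\alpha$, and $a_\alpha$ has the type of $a$ over all choices up to $Z'_\alpha$. For $\alpha<\beta$ we get $a_\alpha Z_\beta\equiv a_\alpha Z'_\beta$ and $a_\beta Z_\alpha\not\equiv a_\beta Z'_\alpha$. This contradicts Proposition \ref{stable}(2).

To a $\theta_1$-tuple $Z$ in $\C$ assign the type over $Z$ copied from that of $a$ over any $Z'\equiv_CZ$ in $M$. Any $2^{\theta_1}$ of these types are jointly realized, by saturation of $M$. By Propositions \ref{stable}(3) and \ref{tame} they determine exactly one type over each EM-set. This defines a global type, and the uniqueness shows that $C$ is a base. Since $M$ is tame, $a$ is generic over $M$. Any small set can be moved into $M$ over a given small subset of $M$. This gives the uniqueness in (1), and non-algebraicity with $\varepsilon=d(a,M)$.

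(2) A base of $\gl(a/M_{\sigma_0^+})$ lies in some earlier $M_\alpha$.

(3) Choose a long sequence $a_0,b_0,a_1,b_1,\dots$ realizing $p$ and $q$ alternately, over $A$ and all earlier terms. Proposition \ref{stable}(2) gives $\alpha<\beta$ with $a_\alpha b_\beta\equiv_Aa_\beta b_\alpha$. The left side has the type of $ab$, and $a_\beta\models p\rest Ab_\alpha$.
\end{proof}

\begin{definition}
Write $p\approx q$ if, for every set $A$ and every $\varepsilon>0$, the types $p\rest A$ and $q\rest A$ have realizations within $\varepsilon$ of each other. A non-algebraic global type $q$ is \emph{minimal with root $C$} if $C$ contains a base of $q$, and $q$ is the only global type $p\approx q$ with $p\rest C=q\rest C$.
\end{definition}

The relation $\approx$ is an equivalence relation, and it preserves non-algebraicity.

\begin{lemma}\label{almost}
Let $M$ be large and contain a base of $p$. Then $a$ is almost $p$-generic over $M$ iff $\gl(a/M)\approx p$. Hence, if $p$ is minimal with a small root $C\subseteq M$, a realization of $p\rest C$ which is almost generic over $M$ is generic over $M$.
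\end{lemma}

\begin{proof}
The implication from right to left is immediate. If $\approx$ fails, then by goodness it fails over a small set, which can be moved into $M$ over the two bases.
\end{proof}

The last assertion holds inside any large model, since it can be checked in submodels of density $\kappa$, and these embed in $\C$. The next lemma is where we use that the elements with finite support are dense.

\begin{lemma}[Continuity]\label{cont}
Let $p$ have a base in $E(\gamma)$, where $\gamma<\kappa$. Let $\langle I_\alpha\mid\alpha<\delta\rangle$ be an increasing chain of sets of ordinals, each containing $0$ and closed under $\beta\mapsto\beta+\xi$ for all $\xi<\kappa$. Let $I$ be the union. If $a$ is almost $p$-generic over each $E(I_\alpha)$, then it is almost $p$-generic over $E(I)$.
\end{lemma}

\begin{proof}
Choose $a'$ within $\varepsilon$ of $a$ and with a finite support $u$. The points of $u$ cut $I\setminus(\gamma\cup u)$ into finitely many convex pieces. Let $I_\alpha$ contain $u\cap I$ and the least element of each piece. Then each piece either lies in $I_\alpha$, or has an initial segment of type $\kappa$ in $I_\alpha$.

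So any small $Z\subseteq E(I)$ can be moved to some $Z'\subseteq E(I_\alpha)$ by an increasing map fixing $\gamma\cup u$. Now $a'$ is within $2\varepsilon$ of a realization of $p\rest Z'$, and hence of a realization of $p\rest Z$. The latter is within $3\varepsilon$ of $a$.
\end{proof}

\begin{proposition}[Existence of Minimal Types]\label{min exist}
For every non-algebraic global type $p$ there is a minimal $q\approx p$ with a small root.
\end{proposition}

\begin{proof}
By goodness it suffices to find a root of any size. Suppose that there is none. We may assume that $p$ has a base in $E(\gamma)$ with $\gamma<\kappa$. We build a continuous chain $M_\alpha=E(I_\alpha)$, $\alpha\leq\sigma_0^+$, with $I_\alpha$ of size $\kappa$ and as in Lemma \ref{cont}. Along a run we follow an element $a_\alpha$ such that $p_\alpha:=\gl(a_\alpha/M_\alpha)\approx p$.

Start with $a_0\models p\rest M_0$. Since $M_\alpha$ is not a root of $p_\alpha$, there is $p_{\alpha+1}\approx p_\alpha$ which differs from $p_\alpha$ but has the same restriction to $M_\alpha$. Let $M_{\alpha+1}$ contain a base of it, and let $a_{\alpha+1}\models p_{\alpha+1}\rest M_{\alpha+1}$. At limits, Lemmas \ref{almost} and \ref{cont} give $p_\delta\approx p$. The last element $a$ of the run has $\gl(a/M_\alpha)=p_\alpha$ for every $\alpha$, contradicting Lemma \ref{global}(2).
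\end{proof}

For the rest of this section and the next two, fix a minimal type $q$ with a small root $C$. After moving $C$, we may assume that $C\subseteq E(\gamma)$ for some $\gamma<\kappa$. In these sections all elementary maps fix $C$.

Take a small regular cardinal $\gamma_1>\gamma+\theta_1$ and $a\models q\rest E(\gamma_1)$. There is $\gamma_0$ with $\gamma\leq\gamma_0<\gamma_1$ such that $a\in E(\gamma_0\cup J^0)$ for a countable set $J^0$ of ordinals $\geq\gamma_1$. A \emph{block} is a set $J$ of ordinals $\geq\gamma_0$ with the order type of $J^0$. Let $\tau(J)\in E(\gamma_0\cup J)$ be the corresponding copy of $a$.

\begin{lemma}\label{block}
If $S$ is a set of ordinals which misses the convex hull of the block $J$, then $\tau(J)\models q\rest E(S)$.
\end{lemma}

\begin{proof}
We may assume that $\gamma_0\subseteq S$. Suppose first that $S<J$. Any $\theta_1$ points of $S$ can be sent into $\gamma_1$ by an increasing map which fixes $\gamma_0$ and takes $J$ to $J^0$. So the conclusion follows from Proposition \ref{tame}.

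In general, write $S=S^-\cup S^+$ with $S^-<J<S^+$. Above $S^-$ lay out a long sequence of copies $J_\xi<S^+_\xi<J_{\xi+1}$ of $J$ and $S^+$. Put $Z_\xi=E(S^-\cup S^+_\xi)$. Proposition \ref{stable}(2) gives $\zeta<\xi$ with $\tau(J_\zeta)Z_\xi\equiv\tau(J_\xi)Z_\zeta$. The left side has the pattern of $\tau(J)E(S)$, and the first case applies to the right side.
\end{proof}

\section{Isolated types}\label{s:iso}

A finite tuple $a_V=\langle a_i\mid i\in V\rangle$ is \emph{free} over $A\supseteq C$ if, for some ordering of $V$, each $a_i$ realizes $q$ over $A$ and the earlier terms. By Lemma \ref{global}(3) the ordering is irrelevant. All such tuples have the same type over $A$. Hence, if $a_V$ is free over $A$, any set $X$ can be moved over $A$ so that $a_V$ is free over $AX$.

\begin{definition}
A \emph{complex} on a finite set $V$ is a non-empty family $\Delta\subseteq\Pw(V)$ closed under subsets. We let $\dim\Delta$ be the largest size of a member, and put $\Pw^-(s):=\Pw(s)\setminus\{s\}$.
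\begin{enumerate}
\item A \emph{diagram} $A$ on $\Delta$ consists of subsets $A_t$ of $\C$ for $t\in\Delta$, increasing with $t$, and a tuple $a_V$ free over $A_\emptyset$, such that $C\cup a_t\subseteq A_t$. We put $A^*:=a_V\cup\bigcup_tA_t$, and the \emph{size} of $A$ is $|A^*|$. We write $A\subseteq A'$ if the two diagrams have the same $a_V$ and $A_t\subseteq A'_t$ for all $t$.
\item A \emph{boundary} on $s\neq\emptyset$ is a diagram with $V=s$ and $\Delta=\Pw^-(s)$. For $\emptyset\neq t\in\Delta$, the boundary on $t$ obtained by restricting $A$ is $\partial_tA$.
\item The following two notions are defined together, by recursion on the dimension. A tuple $x$ is \emph{isolated} over a closed boundary $B$ if its type over $B^*$ has only one extension to $(B')^*$ for every closed $B'\supseteq B$. A diagram $A$ is \emph{closed} if, for each non-empty $t\in\Delta$, the boundary $\partial_tA$ is closed and $A_t$ is isolated over it.
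\end{enumerate}
\end{definition}

These notions are invariant under elementary maps, so for small sets they make sense in any large model. Isolation passes to subtuples and to closed extensions of the boundary. The diagram $A_t=C\cup a_t$ is closed.

\begin{remark}\label{enlarge}
Let $A$ be closed on $\Delta$. Let $A'$ be a closed extension of its restriction to a subcomplex $\Gamma$, with $a_V$ free over $A'_\emptyset$. Then
\[A'_t:=A_t\cup\bigcup\{A'_u\mid u\in\Gamma,\ u\subseteq t\}\]
defines a closed extension of $A$. Indeed $A'_t=A_t\cup(\partial_tA')^*$ for $t\notin\Gamma$, so this follows by induction on $|t|$.
\end{remark}

In Section \ref{s:prime} we prove the following statement for all $n\geq1$.
\begin{itemize}
\item[$(D_n)$] If $B$ is a closed boundary on a set of size $n$ and $x$ is any tuple, then $x$ is isolated over some closed $B'\supseteq B$.
\end{itemize}
\emph{In the rest of this section we assume $(D_n)$ for $1\leq n\leq\dim\Delta$.}

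\begin{lemma}\label{calculus}
Let $A$ be closed on $\Delta$, and let $t\in\Delta$.
\begin{enumerate}
\item If $a_{V\setminus t}$ is free over $A_tX$, there is a closed $A'\supseteq A$ with $X\subseteq A'_t$, and with $A'_u=A_u\cup A'_{u\cap t}$ for all $u$.
\item Let $f_u$, $u\in\Delta$, be elementary maps on the sets $A_u$, increasing with $u$. Let $a'_V$ be free over $f_\emptyset(A_\emptyset)$, with $f_u(a_u)=a'_u$. Then the union of the $f_u$ and of $a_V\mapsto a'_V$ is an elementary map.
\item The tuple $a_{V\setminus t}$ is free over $A_t$.
\item Let $A'\supseteq A$ be closed, $t\neq\emptyset$, and $f$ elementary on $A_t$. For $u\subsetneq t$ let $e_u\supseteq f\rest A_u$ be elementary on $A'_u$, increasing with $u$. If $f(a_t)$ is free over $e_\emptyset(A'_\emptyset)$, then $f\cup\bigcup_ue_u$ is elementary.
\item Let $A'\supseteq A$ be closed and of size $\leq\theta$. Let $M_u\supseteq A_u$, $u\in\Delta$, be $\theta$-saturated submodels of one model, increasing with $u$. Suppose that $a_V$ is free over all subsets of $M_\emptyset$ of size $\leq\theta$ containing $C$. Then $A'$ can be moved over $A^*$ so that $A'_u\subseteq M_u$ for all $u$.
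\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $t=\emptyset$ use Remark \ref{enlarge}. Otherwise $(D_{|t|})$ gives a closed $B\supseteq\partial_tA$ over which $A_tX$ is isolated. Move $B$ over $A_tX$ so that $a_{V\setminus t}$ is free over $A'_t:=A_t\cup X\cup B^*$. Now apply Remark \ref{enlarge} with $\Gamma=\Pw(t)$.

Part (3) follows from (2) for the complex $\Pw(t)$ on $V$. Namely, move $A_t$ over $A_\emptyset a_t$ so that $a_{V\setminus t}$ is free over its image. By (2), this map together with the identity on $a_V$ is elementary.

(2) We use induction on $|\Delta|$. The case $\Delta=\{\emptyset\}$ is the uniqueness of the type of a free tuple. Otherwise let $s$ be maximal in $\Delta$. Put $\Gamma=\Delta\setminus\{s\}$ and $R=(A\rest\Gamma)^*$. By induction the map is elementary on $R$. So it suffices to show that the type of $A_s$ over $(\partial_sA)^*$ has only one extension to $R$. For this we move $R$ over $(\partial_sA)^*$ into $B^*$, for some closed $B\supseteq\partial_sA$.

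Begin with the boundary $B$ obtained by adding $a_{V\setminus s}$ to every face of $\partial_sA$. Let $e_u$ be the identity for $u\subsetneq s$. Go through the other $u\in\Gamma$ in order of size, noting that $u\cap s\neq s$. We define $e_u:A_u\to B_{u\cap s}$ fixing $a_u$, and enlarge $B$ as we go. By induction, the earlier maps together with the identity on $a_u$ are elementary on $(\partial_uA)^*$, and the image lies in $B_{u\cap s}$. Also by induction, $a_{s\setminus u}$ is free over $B_{u\cap s}$. Extend the map to $A_u$ so that $a_{s\setminus u}$ is free over $B_{u\cap s}\cup e_u(A_u)$, and apply (1). At the end, the induction hypothesis for $\Gamma$ shows that the $e_u$ and the identity on $a_V$ form an elementary map on $R$.

(4) By (2), the maps $e_u$ and $f\rest a_t$ send $\partial_tA'$ elementarily onto a closed extension of $f(\partial_tA)$. Now use that $f(A_t)$ is isolated over $f(\partial_tA)$.

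(5) Define elementary maps $A'_u\to M_u$ fixing $A_u$ by induction on $|u|$, using (4) and saturation. Then apply (2).
\end{proof}

In the next lemma, $J_i$ for $i\in s$ are blocks lying one above another, and $J_t:=\bigcup_{i\in t}J_i$. A \emph{subfamily} of $A$ is any family of subsets $X_t\subseteq A_t$.

\begin{lemma}[Sandwich Lemma]\label{sandwich}
Let $V=s$, and let $\Delta$ be $\Pw(s)$ or $\Pw^-(s)$.
\begin{enumerate}
\item If $\gamma_0\leq\gamma\leq J_s$, then the diagram $F_t:=E(\gamma\cup J_t)$, with $a_i:=\tau(J_i)$, has a closed extension.
\item For each $\theta$ there is $\theta'$ with the following property. If $X$ is a subfamily of size $\leq\theta$ of a closed diagram $A$, there are closed diagrams $A'\supseteq A$ and $A^0\subseteq A'$ such that $A^0$ contains $X$ and has size $\leq\theta'$.
\end{enumerate}
\end{lemma}

Before the proof we describe how (1) is used. Let $A$ be closed and let $\rho>\gamma_0+\theta_0$ be a cardinal. Choose $I\supseteq\rho$ with a last element, as large as we please, and blocks above it such that $I\cup J_s$ is $\rho$-spaced. Put $\gamma=\max I+1$ and $G_t=E(I\cup J_t)$. By Lemma \ref{calculus}(5) and part (1), after moving $A$ we have
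\[A\subseteq G\subseteq F\subseteq A'\quad\text{with $A'$ closed.}\]
We call this configuration, or any elementary image of it, a \emph{$\rho$-sandwich} over $A$. Note that $F^*$ is an EM-set. The map $\pi$ of Lemma \ref{compress}, applied to $I\cup J_s$, fixes $\max I$ and $J_s$. This yields:
\begin{itemize}
\item[$(*)$] If $\B$ contains the sandwich and $\rho+1\subseteq\B$, then any set $Y$ of size $<\rho$ can be moved over $G^*[\B]$ so that it has a support contained in $\B$, and so that each $Y\cap G_t$ goes into $F_t[\B]$.
\end{itemize}

\begin{proof}[Proof of Lemma \ref{sandwich}]
We use induction on $|s|$; the case $s=\emptyset$ is trivial. Along the way we prove the following, using only $(D_n)$ for $n<|s|$.
\begin{itemize}
\item[$(H_s)$] For each $\theta$ there is $\theta'$ such that, if a $\theta$-tuple is isolated over a closed boundary $B$ on $s$, then it is isolated over a closed boundary of size $\leq\theta'$ contained in a closed extension of $B$.
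\end{itemize}

\emph{Proof of (1).} All placements of the blocks give the same type, so we may choose the placement. Let $i\in s$ be the index of the lowest block, and put $s'=s\setminus\{i\}$. Put the blocks $J_j$, $j\in s'$, above a very large cardinal $\gamma'$. By induction, $\langle E(\gamma'\cup J_t)\mid t\subseteq s'\rangle$ has a closed extension $A^+$. By (2) for $\Pw(s')$, after extending $A^+$ there is a closed $A^-\subseteq A^+$ which contains $\langle E(\gamma\cup J_t)\mid t\subseteq s'\rangle$, and whose size is bounded in terms of $\gamma$ alone. So we can place $J_i$ between $\gamma$ and $\gamma'$ with its convex hull missing a support of $A^-_{s'}$. By Lemma \ref{block}, $a_i\models q\rest A^-_{s'}$.

For $t\subseteq s'$ put $B_t=A^-_t$, and put $B_{t\cup\{i\}}=A^-_t\cup\{a_i\}$ if $t\cup\{i\}\in\Delta$. This is a closed diagram on $\Delta$. For these $t$, in order of size, we define elementary maps $e_t:A^+_t\to B_{t\cup\{i\}}$ which fix $A^-_t$ and increase with $t$, enlarging $B$ as we go.

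Let $e_\emptyset$ be the identity. Since $a_{s'}$ is free over $A^+_\emptyset$, Lemma \ref{calculus}(1) puts its image into $B_{\{i\}}$. For $t\neq\emptyset$, the earlier maps together with the identity on $A^-_t$ are elementary, by Lemma \ref{calculus}(4). Extend their union to $A^+_t$ so that $a_{s'\setminus t}$ is free over $B_{t\cup\{i\}}\cup e_t(A^+_t)$, and apply Lemma \ref{calculus}(1) again.

The union of all the $e_t$ with the identity on $A^-_{s'}\cup\{a_i\}$ is elementary. For $\Delta=\Pw(s)$ it is just $e_{s'}$. For $\Delta=\Pw^-(s)$ this is Lemma \ref{calculus}(4) at $s'$, or is trivial if $s'=\emptyset$. Since $F_{t\cup\{i\}}\subseteq A^+_t$, this map sends $F$ into $B$ face by face. Moving $B$ back proves (1).

\emph{Part (2) follows from $(H_t)$ for the non-empty $t\in\Delta$.} Go through these $t$ in order of decreasing size. The set $X_t$ is isolated over $\partial_tA$. So it is isolated over a closed $B^t$ of bounded size, contained in a closed extension of $\partial_tA$. Move that extension over $A_t$ so that $a_{V\setminus t}$ is free over it and $A_t$, and enlarge $A$ by Remark \ref{enlarge}. Then add $B^t_u$ to $X_u$ for each $u\subsetneq t$. At the end, $A^0_t:=C\cup a_t\cup\bigcup_{u\subseteq t}X_u$ is closed, by induction on $|t|$.

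\emph{Proof of $(H_s)$.} We now have (1) and (2) for $\Pw^-(s)$. Let the $\theta$-tuple $x$ be isolated over $B$, where $\theta\geq|\gamma_0|$, and put $\nu=\theta^\dagger$. Take a sandwich over $B$, and then a $\nu^+$-sandwich over its last term:
\[B\subseteq F^0\subseteq B^1\subseteq G\subseteq F\subseteq B^2.\]
Let $\theta'$ be the bound given by (2) for $2^\nu$. If $G$ is chosen large enough, Lemma \ref{calculus}(5) ensures the following.
\begin{enumerate}
\item[(a)] Each subfamily of $B^1$ of size $\leq2^\nu$ lies in a closed $B^0\subseteq G$ of size $\leq\theta'$.
\item[(b)] If $x$ is not isolated over such a $B^0$, then two realizations of its type over $(B^0)^*$ differ over a set $Z\subseteq G^*$ of size $\leq\nu$.
\end{enumerate}
For (b), the two realizations differ over some closed extension of $B^0$. By a sandwich and Proposition \ref{tame}, they differ over a set of size $\leq\nu$ in a further closed extension. Only a set of types is involved, so the size of that extension is bounded independently of $G$. Hence it can be moved into $G$ over $(B^0)^*$.

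Take $\B\supseteq2^\nu+1$ of size $2^\nu$ and closed under $\nu$-sequences. Use (a) to find $B^0$ containing every $F^0_t\cap\B$. Suppose that $x$ is not isolated over $B^0$, and let $x',x'',Z$ be given by (b). By $(*)$ we may assume that $x',x''\in\B$ and $Z\subseteq F^*$, while $x'$ and $x''$ still have the type of $x$ over $(F^0)^*\cap\B$.

By elementarity, $x'$ and $x''$ have the type of $x$ over every subset of $(F^0)^*$ of size $\leq\nu$. By Proposition \ref{tame} they have it over $(F^0)^*\supseteq B^*$. But they differ over $(B^2)^*$, which contradicts the isolation of $x$ over $B$.
\end{proof}

The point of the next statement is that $X$ need not be a member of $\B$.

\begin{corollary}\label{envelope}
Let $\Delta$ be as in Lemma \ref{sandwich} and let $A$ be closed. There is a $\kappa$-sandwich $A\subseteq G\subseteq F\subseteq A'$ with the following property. If $\B$ is a $\kappa$-model containing it and $X$ is a small subfamily of $A$ contained in $A^*[\B]$, then $X$ lies in a small closed diagram $A^0$ with $A^0_t\subseteq F_t[\B]$ for all $t$.
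\end{corollary}

\begin{proof}
By Lemma \ref{sandwich}(2), goodness and Lemma \ref{calculus}(5), we can take $G$ so large that every small subfamily of $A$ lies in a small closed subdiagram of $G$. Move that subdiagram by $(*)$.
\end{proof}

\section{Prime models}\label{s:prime}

We now allow $V$ to be infinite, with $\Delta$ consisting of finite subsets of $V$.

\begin{definition}
A \emph{$\kappa$-system} $M$ on $\Delta$ in a large model $N$ consists of submodels $M_t$ of $N$ of density $\kappa$, increasing with $t\in\Delta$, and elements $a_i\in N$ for $i\in V$. We require that $C\cup a_t\subseteq M_t$, and that finite subtuples of $a_V$ be free over the small subsets of $M_\emptyset$ containing $C$. We define $M^*$ and $\partial_tM$ as for diagrams.

A small tuple is \emph{isolated over} $\partial_tM$ if it is isolated over a small closed subdiagram of $\partial_tM$. The face $M_t$, for $t\neq\emptyset$, is \emph{atomic} if all its small tuples are isolated over $\partial_tM$. It is \emph{weakly atomic} if this holds for the members of some increasing $\omega$-sequence of small submodels with dense union. A system is (weakly) atomic if all these faces are.
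\end{definition}

\begin{lemma}\label{prime}
Assume $(D_n)$ for $1\leq n\leq\dim\Delta$, and let $M$ be an atomic $\kappa$-system on $\Delta$ in $N$.
\begin{enumerate}
\item Let $V$ be finite. Every small subfamily of $M$ lies in a small closed subdiagram of $M$. Hence every isomorphism of $M$ with another $\kappa$-system is locally elementary on $M^*$. If $V=s$ and $\Delta=\Pw^-(s)$, then $M^*$ is tame.
\item Let $V=s$ and $\Delta=\Pw^-(s)$, and let $M_s$ be weakly atomic over $M$. Every locally elementary map $h$ from $M^*$ into a large model $N'$ extends to an embedding of $M_s$. If $N'$ is a weakly atomic face over $h(M)$, then $h$ extends to an isomorphism.
\item $M$ is isomorphic to every atomic $\kappa$-system on $\Delta$. Any isomorphism between their restrictions to a subcomplex extends.
\item Let $V=s$ and $\Delta=\Pw^-(s)$, and assume $(D_{|s|})$. Then $N$ contains a weakly atomic face $M_s$ over $M$.
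\end{enumerate}
\end{lemma}

Here an isomorphism of systems is a compatible family of isomorphisms of the faces, together with the map matching the elements $a_i$.

\begin{proof}
(1) Add isolating subdiagrams in order of decreasing $|t|$, as in the proof of Lemma \ref{sandwich}(2). The second assertion is then Lemma \ref{calculus}(2). For the third, a small sandwich over a small closed subdiagram can be moved into $M$, by Lemma \ref{calculus}(5).

(2) Let $\langle Y_k\mid k<\omega\rangle$ witness weak atomicity. Suppose that $f_k$ is defined on $Y_k$ and that $f_k\cup h$ is locally elementary. Let $Y_{k+1}$ be isolated over a small closed $B\subseteq M$. By saturation of $N'$, extend $f_k$ to $Y_{k+1}$ so that $f_{k+1}\cup h\rest B^*$ is elementary. By (1) and isolation, $f_{k+1}\cup h$ is locally elementary. The limit is an embedding, and it extends $h$ by continuity. For an isomorphism, go back and forth.

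(3) Use Lemma \ref{kappa cat} at $\emptyset$, and then (1) and (2) by induction on $|t|$.

(4) We choose increasing small submodels $Y_k$ of $N$, each isolated over $M$, whose union contains a dense subset of $M^*$. Given $Y_k$ and the next small piece $Z$ of $M^*$, take a small submodel $Y\supseteq Y_k\cup Z$. Take a small closed $B\subseteq M$ with $Z\subseteq B^*$ over which $Y_k$ is isolated. By $(D_{|s|})$ and goodness, $Y$ is isolated over a small closed $B'\supseteq B$. Move $B'$ into $M$ over $B^*$, carrying $Y$ along inside $N$. The image of $Y_k$ has the same type as $Y_k$ over the image of $B'$, by isolation. So we can arrange that $Y_k$ is fixed. Let $Y_{k+1}$ be the image of $Y$, and put $M_s=\cl(\bigcup_kY_k)$.
\end{proof}

\begin{theorem}\label{density}
For every $n\geq1$, both $(D_n)$ and the following statement hold.
\begin{itemize}
\item[$(S_n)$] For every good $\kappa>\gamma_0$, each weakly atomic $\kappa$-system on $\Pw(s)$ with $|s|=n$ is atomic.
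\end{itemize}
\end{theorem}

\begin{proof}
Assume both statements below $n$, and let $|s|=n$. Let $\kappa<\kappa'$ be good. By Lemma \ref{prime}(4) and the induction hypothesis, there is an atomic $\kappa'$-system $M$ on $\Pw^-(s)$ in $\C$.

Choose increasing closed subdiagrams $A^k$ of $M$, for $k<\omega$, of size $<\kappa'$ and with dense union in each face. We arrange that $A^{k+1}$ contains a sandwich $A^k\subseteq G^k\subseteq F^k$ as in Corollary \ref{envelope}. This is possible by goodness of $\kappa'$ and Lemmas \ref{calculus}(5) and \ref{prime}(1). Fix also isomorphisms $M_t\cong E(\kappa')$ over $C$. We consider $\kappa$-models $\B$ containing all these objects, and write $M[\B]$ for the system with faces $M_t[\B]$.

\begin{claim}\label{club}
$M[\B]$ is an atomic $\kappa$-system. For a continuous increasing chain $\langle\B_\alpha\rangle$ of length $<\kappa$, the chain $W_\alpha:=M[\B_\alpha]^*$ is smooth.
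\end{claim}

\begin{proof}[Proof of Claim \ref{club}]
The face $M_t[\B]$ is the closure of the increasing union of the models $F^k_t[\B]$. Choose increasing small submodels $Y_k\lk F^k_t[\B]$ whose union is dense. Corollary \ref{envelope}, applied to $A^{k+1}$, shows that $Y_k$ is isolated over $\partial_tM[\B]$. So $M[\B]$ is weakly atomic. By the induction hypothesis it is atomic, and $M[\B]^*$ is tame by Lemma \ref{prime}(1).

Consider a run below a limit $\delta$, and the induced map $h$ from $W_\delta$ into the direct limit. It is an embedding on each face. By Lemma \ref{prime}(1), it suffices to show that $h(a_s)$ is free over the small subsets of $h(M_\emptyset[\B_\delta])$.

Fix $i\in s$ and put $t=s\setminus\{i\}$. The tuple $h(a_t)$ is free, since it lies in one face. Identify $M_t$ with $E(\kappa')$, so that $M_t[\B_\alpha]$ becomes $E(\kappa'\cap\B_\alpha)$. By Lemma \ref{match}(1), some $a\in\C$ matches $h(a_i)$ over $E(\kappa'\cap\B_\delta)$. By Lemma \ref{calculus}(3), $a$ is $q$-generic over $E(\kappa'\cap\B_\alpha)$ for each $\alpha<\delta$. So it is almost generic over $E(\kappa'\cap\B_\delta)$ by Lemma \ref{cont}, and generic by minimality and Lemma \ref{almost}. Thus $h(a_i)$ is generic over $h(M_t[\B_\delta])$, as required.
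\end{proof}

\emph{Proof of $(D_n)$.} Suppose that the $\theta$-tuple $x$ is not isolated over any closed extension of the closed boundary $B^0$. Then neither is any tuple with the same type over $(B^0)^*$. Put $\nu=\theta^\dagger$, and let $\sigma$ be the least cardinal with $2^\sigma>2^\nu$. Take $\kappa$ above $2^\nu$ and the size of $B^0$. After moving $B^0$ and $x$, we may assume that $B^0\subseteq M$.

For $\eta\in{}^{\leq\sigma}2$ we build $\kappa$-models $\B_\eta\ni B^0$, increasing and continuous along branches. Along each branch we build a run on the sets $W_\eta=M[\B_\eta]^*$, following tuples $x_\eta$, with $x_{\langle\rangle}=x$. Claim \ref{club} and Remark \ref{run remark} take care of the limit stages.

At a successor stage, note that $|W_\eta|\leq2^\kappa<\kappa'$. So $M[\B_\eta]$ lies in a closed $B\subseteq M$ of size $<\kappa'$. Since $x_\eta$ is not isolated over $B$, two realizations $x_{\eta0},x_{\eta1}$ of its type over $B^*$ differ over a closed $B'\supseteq B$. By a sandwich and Proposition \ref{tame}, we may assume that they differ over a set $Z_\eta\subseteq(B')^*$ of size $\leq\nu$. By goodness of $\kappa'$ and Lemma \ref{calculus}(5), we may also assume that $B'\subseteq M$. Let $\B_{\eta0}=\B_{\eta1}$ contain $Z_\eta$.

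The $2^\sigma$ tuples $x_\eta$ with $\eta\in{}^\sigma2$ have distinct types over $\bigcup_\eta Z_\eta$. This set has size $\leq2^\nu$, contradicting Proposition \ref{stable}(1).

\emph{Proof of $(S_n)$.} Now $\kappa$ is given. Fix $\theta<\kappa$. We build a continuous chain $\langle\B_\alpha\mid\alpha\leq\theta^+\rangle$ and a run $\langle N_\alpha\rangle$ along it, such that every small tuple from $f_{\alpha,\alpha+1}(N_\alpha)$ is isolated over $M[\B_{\alpha+1}]$.

Given $N_\alpha$, take a closed $B\subseteq M$ of size $<\kappa'$ containing $M[\B_\alpha]$. By $(D_n)$ there is a closed diagram $A$ on $\Pw(s)$ with $B\subseteq\partial_sA$ and $N_\alpha\subseteq A_s$. Apply Corollary \ref{envelope} to $A$, with a $\kappa$-model which contains a dense subset of $N_\alpha$. We obtain a closed $A'\supseteq A$, and a subfamily $Y$ of $\partial_sA'$ of density $\leq\kappa$, such that every small tuple from $N_\alpha$ is isolated over a small closed boundary contained in $Y$.

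By goodness we may take $A'$ of size $<\kappa'$. Move $\partial_sA'$ into $M$ over $B^*$, and let $f_{\alpha,\alpha+1}$ be the accompanying map on $N_\alpha$. Choose $\B_{\alpha+1}$ so that $M[\B_{\alpha+1}]$ contains the image of $Y$. Let $N_{\alpha+1}$ contain $W_{\alpha+1}$ and the image of $N_\alpha$. At limits take direct limits.

Every $\theta$-tuple of the last model $N_{\theta^+}$ comes from an earlier stage. So it is isolated over the atomic system $M[\B_{\theta^+}]$.

Finally, let $P$ be a weakly atomic $\kappa$-system on $\Pw(s)$. Its boundary $\partial_sP$ is atomic by induction, so it is isomorphic to $M[\B_{\theta^+}]$ by Lemma \ref{prime}(3). By Lemma \ref{prime}(1) and (2), the isomorphism extends to an embedding of $P_s$ into $N_{\theta^+}$. Hence every $\theta$-tuple of $P_s$ is isolated over $\partial_sP$. Since $\theta<\kappa$ was arbitrary, $P$ is atomic.
\end{proof}

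Given an atomic $\kappa$-system on the complex $[V]^{<\omega}$, write $P(V)$ for the closure of the union of its faces. We call such a model \emph{standard}. Since $q$ is non-algebraic, $\|P(V)\|=\kappa+|V|$.

\begin{corollary}\label{standard}
An atomic $\kappa$-system in a large model $N$, on a subcomplex of $[V]^{<\omega}$, extends inside $N$ to an atomic $\kappa$-system on $[V]^{<\omega}$. The model $P(V)$ is unique up to isomorphism over the given system. Its isomorphism type depends only on $|V|$.
\end{corollary}

\begin{proof}
Add the missing faces in order of size, using Lemma \ref{prime}(4) and Theorem \ref{density}. Uniqueness is Lemma \ref{prime}(3).
\end{proof}

\section{Vaughtian Pairs}\label{s:vp}

In \cite{GrVa} a Vaughtian pair is a proper extension which adds no realization of a minimal type. In a metric structure an extension may interact with a type without realizing it, so we use the following version.

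\begin{definition}
Let $M\lk M'$ be distinct submodels of $\C$ of density $\kappa$, and let $r$ be a non-algebraic global type with a base in $M$. We call $(M,M')$ an \emph{$r$-Vaughtian pair} if every element which is $r$-generic over $M$ is $r$-generic over $M'$.
\end{definition}

\begin{theorem}\label{no vp}
There are no $r$-Vaughtian pairs.
\end{theorem}

\begin{proof}
Suppose that $(M,M')$ is one. By Proposition \ref{min exist} there is a minimal $q\approx r$ with a small root. Moving the root over a base of $r$, we may assume that it lies in $M$.

First, $(M,M')$ is $q$-Vaughtian. Indeed, let $a$ be $q$-generic over $M$. By $q\approx r$ and Lemma \ref{match}(1), $a$ is a limit of elements which are $r$-generic over $M$, and hence over $M'$. So $a$ is almost $q$-generic over $M'$, and Lemma \ref{almost} applies.

Fix $b\in M'\setminus M$ and put $p=\gl(b/M)$. Let $C'\subseteq M$ be the union of the root of $q$ and a base of $p$.

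\begin{claim}\label{orth}
Let $Q\supseteq C'$ be a submodel of $\C$ of density $\kappa$. If $a$ is $q$-generic over $Q$ and $b'$ is $p$-generic over $Q$, then $a$ is $q$-generic over $Qb'$ and $b'$ is $p$-generic over $Qa$.
\end{claim}

\begin{proof}[Proof of Claim \ref{orth}]
Take an isomorphism $h:M\to Q$ over $C'$. Then $b$ matches $b'$, so some $ba'$ matches $b'a$. The element $a'$ is $q$-generic over $M$, hence over $M'\ni b$. This gives the first assertion. The second follows by Lemma \ref{global}(3).
\end{proof}

Choose $\langle a_i\mid i\in V\rangle$ in $\C$, each realizing $q$ over $M$ and the earlier terms, where $|V|\geq g(2^\kappa)$. Corollary \ref{standard}, for this $q$, gives an atomic system $\langle M_t\mid t\in[V]^{<\omega}\rangle$ with $M_\emptyset=M$. The model $P(V)$ is $2^\kappa$-saturated, so it contains a realization $b'$ of $p\rest M$. We show by induction on $|t|$ that $b'$ is $p$-generic over every $M_t$. Since $p$ is non-algebraic, $b'$ then has positive distance from $P(V)$, which is absurd.

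Suppose that $b'$ is generic over $M_t$, and let $s=t\cup\{i\}$ with $i\notin t$. Let $A$ be a small closed subdiagram of the system on $\Pw(s)$, with $C'\subseteq A_\emptyset$. By Lemma \ref{prime}(1), it suffices to show that $b'\models p\rest A_s$.

By Lemma \ref{calculus}(3) and Claim \ref{orth}, we have $a_i\models q\rest A_tb'$ and $b'\models p\rest A_ta_i$. The first fact and Lemma \ref{calculus}(1) give a closed $A'\supseteq A$ with $b'\in A'_t$ and $A'_u=A_u\cup A'_{u\cap t}$ for all $u$. The second gives an elementary map $f$ on $A_s$, fixing $A_ta_i$, with $b'\models p\rest f(A_s)$. By Lemma \ref{calculus}(4) and induction on $|u|$, the union of $f\rest A_u$ and the identity on $A'_{u\cap t}$ is elementary for each $u\subseteq s$. For $u=s$ this shows that $b'\models p\rest A_s$.
\end{proof}

From now on, fix one minimal type $q$ with a small root $C$. There is one, by Lemma \ref{global}(1) and Proposition \ref{min exist}.

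\begin{corollary}\label{realize q}
Suppose that $C\subseteq M\lk N$ and $\kappa\leq\|M\|<\|N\|$. Then some $c\in N$ is $q$-generic over $M$.
\end{corollary}

\begin{proof}
Put $\sigma=\sigma_0^+$. Choose a strictly increasing continuous chain $\langle Q_\alpha\mid\alpha\leq\sigma\rangle$ of submodels of $N$ with $Q_0=M$. Let $\B$ be a $\kappa$-model containing this chain and $C$. The models $M_\alpha:=Q_\alpha[\B]$ have density $\kappa$, and form a strictly increasing continuous chain. By Lemma \ref{kappa cat} we may regard it as a chain in $\C$.

Follow an element $c_\alpha$ along a run, starting with $c_0\models q\rest M_0$. Suppose that $c_\alpha\notin M_\alpha$. By Theorem \ref{no vp} we can choose $c_{\alpha+1}$ with the same local type over $M_\alpha$ so that
\[\gl(c_{\alpha+1}/M_{\alpha+1})\neq\gl(c_\alpha/M_\alpha).\]
By Lemma \ref{global}(2), this cannot go on for $\sigma$ steps. So some $c=c_\alpha$ lies in $M_\alpha$, and it is $q$-generic over $M_0$.

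Return to $N$. Let $Z\subseteq M$ be small, and choose $c'\in N\cap\B$ within $\varepsilon$ of $c$. Every small type has a code in $V_\kappa\subseteq\B$. So by elementarity there is $Z'\subseteq M\cap\B$ with $c'Z'\equiv_Cc'Z$. Since $c\models q\rest Z'$, some realization of $q\rest Z$ is within $\varepsilon$ of $c'$, and so within $2\varepsilon$ of $c$. Thus $c$ is almost generic over $M$. By Lemma \ref{almost} it is generic.
\end{proof}

\section{The Main Result}\label{s:main}

It remains to turn realizations of $q$ into realizations of all types, and these into an isomorphism. Claim \ref{saturated} is our counterpart of Theorem 5.1 of \cite{GrVa}.

\begin{theorem}\label{main}
Let $\K$ be a metric AEC which is categorical in a proper class of cardinals, and let $\kappa$ be good. Then $\K$ is categorical in every $\mu\geq\kappa$.
\end{theorem}

\begin{proof}
By Lemma \ref{kappa cat} and Corollary \ref{standard}, it suffices to show that every large model is standard. We use induction on its density $\mu$. A model of density $\kappa$ contains a copy of $C$, so it has the form $P(\emptyset)$. Let $\|N\|=\mu>\kappa$.

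We begin with an observation about any standard model $P(V)$.
\begin{itemize}
\item[$(**)$] The local type over $P(V)$ of a small tuple $z$, in any extension of $P(V)$, is realized in a standard extension $P(V\cup V_1)$ with $|V_1|\leq|z|+\aleph_0$.
\end{itemize}
To see this, build $P(V\cup V')$ in $\C$ with $V'$ so large that this model is $|P(V)|$-saturated. Identify $P(V)$ with the corresponding submodel. By Lemma \ref{match}(1) the local type is realized in $\C$, and by saturation it is realized in $P(V\cup V')$. Each element of the realization needs only countably many indices.

\begin{claim}\label{saturated}
Let $M\lk N$ with $\kappa\leq\|M\|<\mu$. Every local type over $M$ of a small tuple in an extension of $M$ is realized in $N$.
\end{claim}

\begin{proof}[Proof of Claim \ref{saturated}]
By the induction hypothesis, $M=P(V)$. Use Corollary \ref{realize q} to choose $\kappa$ elements of $N$ in succession, each $q$-generic over a submodel of density $\|M\|$ containing $M$ and the earlier ones. By Corollary \ref{standard}, every $P(V\cup V_1)$ with $|V_1|\leq\kappa$ embeds in $N$ over $M$. Now apply $(**)$.
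\end{proof}

\begin{claim}\label{absorb}
Suppose that $P(V)\lk N$, $|V|<\mu$ and $c\in N$. The system extends inside $N$ so that $c\in P(V\cup V_1)$, for some countable $V_1$.
\end{claim}

\begin{proof}[Proof of Claim \ref{absorb}]
Put $M=P(V)$. By $(**)$, the local type of $c$ over $M$ is realized by some $c^*$ in an abstract standard extension $N^*=P(V\cup V_1)$, with $V_1$ countable. Choose a countable $V_0\subseteq V$ with $c^*\in Y:=P(V_0\cup V_1)$. Let $Y_k$ be increasing small submodels of $Y$ which contain $c^*$ and $a_{V_1}$ and have dense union.

We find increasing maps $f_k:Y_k\to N$, extending $c^*\mapsto c$, such that $f_k\cup\id_M$ is locally elementary. At each step, take $M'\lk N$ of density $<\mu$ containing $M$ and the image so far. It is standard by induction, so we may regard it as a submodel of $\C$. Lemma \ref{match}(1), applied to $M$ and its inclusion in $N^*$, gives the required extension with values in $\C$. Claim \ref{saturated} for $M'$ replaces these by values in $N$.

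The limit is an embedding $f:Y\to N$ with $f(c^*)=c$. It fixes $P(V_0)$, by continuity. Finite subtuples of $a_V\cup f(a_{V_1})$ are free over the small subsets of $M_\emptyset$. So the given system and the image under $f$ of the system of $Y$ together form an atomic system on $[V]^{<\omega}\cup[V_0\cup V_1]^{<\omega}$. Complete it inside $N$ by Corollary \ref{standard}.
\end{proof}

Enumerate a dense subset of $N$ in order type $\mu$. Start with any $P(\emptyset)\lk N$ and apply Claim \ref{absorb} to each element in turn, taking unions of systems at limits. At stage $\xi<\mu$ the index set has size at most $|\xi|+\aleph_0<\mu$, so the construction continues. At the end $N=P(V)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro thm}]
A metric AEC with $\LS(\K)\leq\theta$ is determined by its models of density $\leq\theta$ and the ordering on them. So, up to renaming the vocabulary, there is only a set of such classes. If the categoricity cardinals of $\K$ are bounded, let $H_{\K}$ be the least cardinal above all of them. Otherwise, by Theorem \ref{main}, let $H_{\K}$ be the least cardinal from which $\K$ is always categorical. Let $H(\theta)$ be the supremum of the $H_{\K}$. A class which is categorical in some $\lambda\geq H(\theta)$ falls under the second case, so it is categorical in every $\mu\geq H(\theta)$.
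\end{proof}

The threshold $H(\theta)$ comes from reflection and replacement. Our argument gives no explicit bound for it in terms of the beth function.

\begin{thebibliography}{MaPa}

\bibitem[BaLa]{BaLa} J. Baldwin and A. Lachlan, On strongly minimal sets, \emph{J. Symbolic Logic} 36 (1971).

\bibitem[BY]{BY} I. Ben Yaacov, Uncountable dense categoricity in cats, \emph{J. Symbolic Logic} 70 (2005).

\bibitem[Bo]{Bo} W. Boney, A presentation theorem for continuous logic and metric abstract elementary classes, \emph{Math. Log. Q.} 63 (2017).

\bibitem[BoVa]{BoVa} W. Boney and S. Vasey, Categoricity and infinitary logics, arXiv:1508.03316.

\bibitem[BoZa]{BoZa} W. Boney and P. Zambrano, Around the set-theoretical consistency of d-tameness of metric abstract elementary classes, arXiv:1508.05529.

\bibitem[Es]{Es} C. Esp\'indola, A complete classification of categoricity spectra of accessible categories with directed colimits, preprint.

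\bibitem[GrVa]{GrVa} R. Grossberg and M. VanDieren, Categoricity from one successor cardinal in tame abstract elementary classes, \emph{J. Math. Log.} 6 (2006), 181--201.

\bibitem[HiHy]{HiHy} \AA. Hirvonen and T. Hyttinen, Categoricity in homogeneous complete metric spaces, \emph{Arch. Math. Logic} 48 (2009).

\bibitem[LiRo]{LiRo} M. Lieberman and J. Rosick\'y, Metric abstract elementary classes as accessible categories, \emph{J. Symbolic Logic} 82 (2017).

\bibitem[MaPa]{MaPa} M. Makkai and R. Par\'e, \emph{Accessible Categories: The Foundations of Categorical Model Theory}, Contemp. Math. 104, AMS, 1989.

\bibitem[NW]{NW} C. St. J. A. Nash-Williams, On well-quasi-ordering transfinite sequences, \emph{Proc. Cambridge Philos. Soc.} 61 (1965).

\bibitem[OA]{OA} OpenAI, Eventual categoricity for abstract elementary classes, preprint, September 2026, github.com/openai/math.

\bibitem[Sh87]{Sh87} S. Shelah, Classification theory for non-elementary classes I, Parts A and B, \emph{Israel J. Math.} 46 (1983).

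\bibitem[Sh]{Sh} S. Shelah, \emph{Classification Theory for Abstract Elementary Classes}, College Publications, 2009.

\bibitem[ShUs]{ShUs} S. Shelah and A. Usvyatsov, Model theoretic stability and categoricity for complete metric spaces, \emph{Israel J. Math.} 182 (2011).

\bibitem[ShVa]{ShVa} S. Shelah and S. Vasey, Categoricity and multidimensional diagrams, \emph{J. Eur. Math. Soc.} 26 (2024), 2301--2372.

\bibitem[Va]{Va} S. Vasey, Shelah's eventual categoricity conjecture in tame abstract elementary classes with primes, \emph{Math. Log. Q.} 64 (2018).

\bibitem[ViZa]{ViZa} A. Villaveces and P. Zambrano, Limit models in metric abstract elementary classes: the categorical case, arXiv:1304.6797.

\bibitem[Za]{Za} P. Zambrano, A stability transfer theorem in d-tame metric abstract elementary classes, arXiv:1108.0444.

\end{thebibliography}

\end{document}
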